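\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
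\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Frobenius stability of irreducible lattices of rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bader, Lubotzky, Sauer and Weinberger conjectured that irreducible lattices of higher rank are stable in the Frobenius norm. We prove this in real rank at least three, allowing simple factors of any rank. For one family, the cocompact lattices in groups with an $\SL_2(\R)$ factor, we assume the congruence subgroup property. The preimage of the lattice in the universal cover is stable without any such assumption. The main tool is a Poincar\'e inequality for almost flat bundles that is uniform in the rank of the bundle.
\end{abstract}

\section{Introduction}

De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} used stability to find the first groups that cannot be approximated by unitary matrices in the Frobenius norm $\|A\|_2=\Tr(A^*A)^{1/2}$. A finitely presented group is Frobenius stable if unitary matrices that nearly satisfy its relations in this norm are near matrices that satisfy them exactly, uniformly in the dimension. They proved that this holds when the second cohomology of the group vanishes for all unitary coefficients.

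Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$ without compact factors. Bader, Lubotzky, Sauer and Weinberger \cite{BLSW} proved that $\Gamma$ is Frobenius stable if \emph{every simple factor} of $G$ has real rank at least three, assuming the congruence subgroup property when some factor is Hermitian. They conjectured that all irreducible lattices of higher rank are Frobenius stable. Their proof rests on property $(T_2)$ of Bader and Sauer \cite{BS}: the cohomology in degrees one and two vanishes for all unitary representations without invariant vectors. This property fails as soon as $G$ has a factor such as $\SL_2(\R)$, $\SL_2(\C)$, $\SL_3(\R)$ or $\Sp_4(\R)$, however large the rank of $G$ may be. We remove the condition on the individual factors.

\begin{theorem*}
Let $G$ be a connected linear semisimple Lie group without compact factors, of real rank at least three, and let $\Gamma<G$ be an irreducible lattice.
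\begin{enumerate}
\item The preimage of $\Gamma$ in the universal cover of $G$ is Frobenius stable.
\item $\Gamma$ is Frobenius stable, except possibly when $\Gamma$ is cocompact, $G$ has a factor locally isomorphic to $\SL_2(\R)$, and $\Gamma$ fails the congruence subgroup property.
\end{enumerate}
\end{theorem*}

For example, $\SL_3(\mathcal O_K)$ and $\Sp_4(\mathcal O_K)$ are Frobenius stable for every number field $K\neq\mathbb Q$. So is $\SL_2(\mathcal O_K)$ when $K$ has at least three infinite places, although it does not have property (T). Serre's congruence subgroup conjecture predicts that the exception in (2) never occurs. We do not remove this exception, and we do not settle the conjecture of \cite{BLSW} in rank two.

The obstruction to stability lies in $H^2(\Gamma,V)$, where $V$ is a limit of conjugation actions on matrices. The troublesome classes come from representations of proper factors of $G$, and our main step is to show that these do not occur in $V$ (Theorem~\ref{thm:fixed}). We regard a quasi-representation as an almost flat bundle over $G/\Gamma$. We take a subbundle that is nearly parallel along one factor and transport it along another. At each stage, the part that stays inside a subbundle of small rank must vary along the first factor, so it is small and can be discarded. The rest is so spread out that it hardly feels a curvature which is small in the Frobenius norm. Since the bundle has finite rank, nothing is left in the limit.

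The estimate for the discarded part compares a multiplicity with a trace, in the spirit of Sarnak and Xue \cite{SX} and of the restricted spectral gap of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}. For other work on spectral gaps in the absence of property (T), see \cite{KS,DV,MY,SG}. Of the results in these four papers we use only the gap for $L^2(G/\Gamma)$. The rest of the proof follows known lines. We diminish the defect as in \cite{DGLT}, induce cocycles of polynomial growth as in \cite{BS}, and pass through the universal cover as in \cite{BLSW}.

\section{Basic definitions and notation}

\subsection*{Quasi-representations and stability}

\begin{definition}
Let $\langle S\mid R\rangle$ be a finite presentation of a group. A \emph{quasi-representation} is a map $\varphi\colon S\to \mathrm U(d)$, extended to words in $S$. Its \emph{defect} is $\df(\varphi)=\max_{r\in R}\|\varphi(r)-1\|_2$. We put $\dist(\varphi,\psi)=\max_{s\in S}\|\varphi(s)-\psi(s)\|_2$.

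The group is \emph{Frobenius stable with linear rate} if there are $C,\delta_0>0$ such that, for all $d$, every $\varphi$ with $\df(\varphi)\le\delta_0$ is within distance $C\df(\varphi)$ of a representation. This property does not depend on the presentation.
\end{definition}

We take $S$ to consist of distinct nontrivial elements. We fix a shortest word for each group element $\lambda$, with each $s\in S$ representing itself, and write $\varphi(\lambda)$ for the value of $\varphi$ on that word.

\subsection*{The lattice and its homogeneous space}

\begin{notation}
Throughout, $G$ and $\Gamma$ are as in the theorem of the introduction. Let $H=H_1\times\dots\times H_l$ be the universal cover of $G$, written as a product of simple factors. Let $Z$ be the kernel of $H\to G$ and let $\Lambda$ be the preimage of $\Gamma$. Let $m$ be the invariant probability measure on $X=H/\Lambda=G/\Gamma$.

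Write $|g|$ for the distance from $g$ to $e$ in a right-invariant Riemannian metric on $H$, and $|x|=\min\{|g|:g\Lambda=x\}$. Let $\nu_r$ be the normalized Haar measure on $\{|g|\le r\}$. Fix a Borel section $\sigma\colon X\to H$ with $|\sigma(x)|=|x|$. Its image contains a neighborhood of $e$. Put
\[
c(g,x)=\sigma(gx)^{-1}g\,\sigma(x)\in\Lambda .
\]
Then $c(gh,x)=c(g,hx)c(h,x)$ and $|c(g,x)|\le2|g|+2|x|$.
\end{notation}

We use the following known facts.
\begin{itemize}
\item[(G1)] No $H_j$ has almost invariant vectors in $L^2_0(X)$, the functions of mean zero. This is the strong spectral gap. It follows from \cite{Cl} and \cite{KM}, as explained in the introduction of \cite{KS}.
\item[(G2)] $\int_X|x|^p\,dm<\infty$ for all $p>0$ \cite[\S5]{KM}.
\item[(G3)] $\Gamma$ is undistorted in $G$ \cite{LMR} and its Dehn function is at most quadratic. For non-cocompact $\Gamma$ the latter is \cite[Theorem 1.1]{LY}, which needs rank at least three.
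\end{itemize}

\begin{lemma}\label{lem:poly}
There are $C$ and $N$ such that every quasi-representation $\varphi$ of $\Lambda$ satisfies
\[
\|\varphi(\lambda)\varphi(\lambda')-\varphi(\lambda\lambda')\|_2\le C(1+|\lambda|+|\lambda'|)^N\df(\varphi)\qquad(\lambda,\lambda'\in\Lambda).
\]
\end{lemma}

\begin{proof}
Let $G=KAN_0$ be an Iwasawa decomposition and lift $AN_0$ to $H$. Then $H/AN_0$ covers the compact manifold $G/AN_0$ with deck group $Z$, and the orbit map $H\to H/AN_0$ is Lipschitz. So $Z$ is undistorted in $H$, and by (G3) so is $\Lambda$. Being a central extension of $\Gamma$ by a finitely generated abelian group, $\Lambda$ has a polynomial Dehn function. The left side is at most $\df(\varphi)$ times the area of the relation formed by the three words.
\end{proof}

The exponent $N$ remains fixed for the rest of the paper.

\section{Stability and the conjugation representation}

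This section collects the main results. They are proved in Sections~\ref{sec:proofs} and~\ref{sec:descent}.

\begin{theorem}\label{thm:cover}
The group $\Lambda$ is Frobenius stable with linear rate.
\end{theorem}

The lattice $\Gamma$ is arithmetic by Margulis's theorem. It has the \emph{congruence subgroup property} if the congruence kernel of the associated simply connected algebraic group is finite.

\begin{theorem}\label{thm:lattice}
The group $\Gamma$ is Frobenius stable with linear rate in each of the following cases:
\begin{enumerate}
\item $\Gamma$ is not cocompact;
\item $G$ has no factor locally isomorphic to $\SL_2(\R)$;
\item $\Gamma$ has the congruence subgroup property.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $\varphi_n$ be quasi-representations of $\Lambda$ of dimensions $d_n$ with $\df(\varphi_n)\to0$, and let $\omega$ be a free ultrafilter on $\mathbb N$. The \emph{conjugation representation} is the Hilbert space ultraproduct $V=\prod_\omega(M_{d_n}(\C),\|\cdot\|_2)$ with the unitary action $\lambda(v_n)=(\varphi_n(\lambda)v_n\varphi_n(\lambda)^*)$.

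For any unitary representation $V$ of $\Lambda$, the induced representation of $H$ is $\Ind V=L^2(X,V)$ with $(g\xi)(gx)=c(g,x)\xi(x)$.
\end{definition}

\begin{theorem}\label{thm:fixed}
If $V$ is a conjugation representation, then every vector of $\Ind V$ that is fixed by one of the factors $H_j$ is fixed by $H$.
\end{theorem}

When $l\ge2$ this is false for general unitary representations, as one sees by restricting a nontrivial representation of $H/H_j$ to $\Lambda$.

\section{From quasi-representations to measurable bundles}

We use a measurable version of the passage from quasi-representations to almost flat bundles \cite{CGM,CD}. A bundle is described by its parallel transport, and curvature is measured in the Frobenius norm.

Let $\M=L^\infty(X,M_d(\C))$ with the unnormalized trace $\tau(f)=\int\Tr f(x)\,dm(x)$. For matrix-valued functions on $X$, the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\tau$.

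\begin{definition}
A \emph{$\delta$-flat bundle} of rank $d$ is a Borel map $U\colon H\times X\to\mathrm U(d)$ with $U(e,x)=1$ such that the unitaries $W_{g,h}(x)=U(gh,x)^*U(g,hx)U(h,x)$ of $\M$ satisfy
\[
\|W_{g,h}-1\|_2\le\delta(1+|g|+|h|)^N\qquad(g,h\in H).
\]
\end{definition}

\begin{proposition}\label{prop:bundle}
There is $C$ such that, for every quasi-representation $\varphi$ of $\Lambda$, the map $U(g,x)=\varphi(c(g,x))$ is a $C\df(\varphi)$-flat bundle.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:poly} gives $\|W_{g,h}(x)-1\|_2\le C'(1+|g|+|h|)^N(1+|x|)^N\df(\varphi)$. Now apply (G2).
\end{proof}

\begin{notation}
Fix a $\delta$-flat bundle and an integer $D\ge1$. A \emph{frame} is a measurable map $Y\colon X\to M_{d\times D}(\C)$ with $\|Y(x)\|_2\le1$ for all $x$. Put $[Y]=(YY^*)^{1/2}\in\M$. For $g\in H$ and $f\in\M$ define
\[
(\pi_gY)(gx)=U(g,x)Y(x),\qquad(\alpha_gf)(gx)=U(g,x)f(x)U(g,x)^* .
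\]
Then $\pi_g$ is unitary, $\alpha_g$ is a trace-preserving automorphism of $\M$, and
\[
\pi_g(fY)=\alpha_g(f)\pi_gY,\qquad[\pi_gY]=\alpha_g[Y],\qquad\pi_g\pi_hY=\pi_{gh}(W_{g,h}Y).
\]
A \emph{random frame} is a random variable with values in the frames. For random matrix-valued functions we write $\|Y\|=(\E\|Y\|_2^2)^{1/2}$.
\end{notation}

The inequalities of Powers--St\o rmer \cite{PS}, H\"older and Araki--Yamagami \cite{AY} give, for any two frames,
\begin{equation}\label{eq:ineq}
\|[Y]-[Y']\|_2^2\le\|YY^*-Y'Y'^*\|_1\le2\|Y-Y'\|_2,\qquad\|[Y]-[Y']\|_2\le\sqrt2\,\|Y-Y'\|_2 .
\end{equation}

The next lemma is the place where the Frobenius norm is essential.

\begin{lemma}\label{lem:curv}
If $Y$ is a random frame with $\E(YY^*)\le\theta1$, then
\[
\|\pi_g\pi_hY-\pi_{gh}Y\|\le\delta\,\theta^{1/2}(1+|g|+|h|)^N\qquad(g,h\in H).
\]
\end{lemma}

\begin{proof}
With $W=W_{g,h}$, the square of the left side is $\tau\big((W-1)\,\E(YY^*)\,(W-1)^*\big)\le\theta\|W-1\|_2^2$.
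\end{proof}

\section{A Poincar\'e inequality for almost flat bundles}\label{sec:poincare}

Fix two different factors $H_i$ and $H_j$. Since $H_i$ is not compact, it contains one-parameter subgroups $a(s)$ and $u(b)$, with $u$ nontrivial, such that
\[
a(s)u(b)a(-s)=u(e^{-s}b).
\]
Let $\mu$ be the normalized Haar measure of $H_j$ on $\{k\in H_j:|k|\le1\}$. The \emph{energy} of a frame along $H_j$ is
\[
\En(Y)=\int\|\alpha_k(YY^*)-YY^*\|_1\,d\mu(k).
\]
For a random frame, $\En(Y)$ denotes the expectation of this quantity. By \eqref{eq:ineq}, $|\En(Y)-\En(Y')|\le4\|Y-Y'\|$.

All constants in this section, including those implicit in $O(\cdot)$, depend only on the data fixed so far in $H$ and $\Lambda$. They never depend on the bundle, on $d$ or on $D$.

\begin{theorem}\label{thm:poincare}
There is $C_1$ with the following property. For all $r,\zeta>0$ there is $\delta>0$ such that, for every $\delta$-flat bundle, every $D$ and every frame $Y$ with $YY^*\le1/D$,
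\[
\|\alpha_{u(1)}[Y]-[Y]\|_2^2\le C_1\Big(\En(Y)+\sup_{|z|\le r}\|\pi_zY-Y\|_2\Big)+\zeta .
\]
\end{theorem}

The proof iterates Proposition~\ref{prop:step} below, for which we need three lemmas. The first says that a subbundle of small rank supports few endomorphisms that vary slowly.

\begin{lemma}\label{lem:rank}
For every $L\ge1$ there is $C$ with the following property. Let $t\ge1$ and $r=e^{-Lt/10}$. Let $P\in\M$ be a projection with $\rank P(x)\le e^{t/10}$ for all $x$. Then there is an orthogonal projection $Q$ on $L^2(\M,\tau)$, of rank at most $2e^{3t/10}$, such that
\[
\|f-Qf\|_2^2\le C\Big(\int\|\alpha_kf-f\|_2^2\,d\mu(k)+\int\|\alpha_zf-f\|_2^2\,d\nu_r(z)+\frac1t\Big)
\]
for every $f\in P\M P$ with $\|f(x)\|_2\le1$ for all $x$.
\end{lemma}

\begin{proof}
Let $T=\iint\alpha_z\alpha_k\,d\nu_r(z)\,d\mu(k)$, and let $T_0$ be the corresponding average of translations on $L^2(X)$. If $w$ is the density of $\nu_r*\mu$ for a suitably normalized Haar measure, then $T_0$ has the kernel
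\[
w_0(y,x)=\sum_{\lambda\in\Lambda}w\big(\sigma(y)\lambda\sigma(x)^{-1}\big).
\]
Since $U$ is unitary, $T$ has an operator-valued kernel whose operator norm is at most $w_0(y,x)$.

Put $\Omega=\{x:|x|\le t\}$. The function $w$ is $O(r^{-\dim H})$ and is supported in $\{|g|\le2\}$. So for $x\in\Omega$ only the $e^{O(t)}$ elements with $|\lambda|\le2t+4$ contribute to the sum, and $w_0(y,x)\le e^{C't}$ with $C'$ depending on $L$. As $\int w_0(y,x)\,dm(y)=1$, the positive contraction $J_0=1_\Omega T_0^*T_01_\Omega$ has trace at most $e^{C't}$.

By (G1), the norm of $T_0$ on $L_0^2(X)$ is at most some $\gamma<1$ that does not depend on $r$. Hence all eigenvalues of $J_0$ but one are at most $\gamma^2$. For $p=\lceil C''t\rceil$ with $C''$ large,
\[
\Tr J_0^{2p}\le1+\gamma^{2(2p-1)}e^{C't}\le2 .
\]

Let $\Pi f=1_\Omega PfP$ and $J=\Pi T^*T\Pi$. At each point, the kernel of $J^p$ has rank at most $e^{t/5}$, and its operator norm is bounded by the kernel of $J_0^p$. Comparing Hilbert--Schmidt norms gives $\Tr J^{2p}\le2e^{t/5}$. Choose $c_0\in(0,1)$, independent of $t$, with $(1-c_0)^{-2p}\le e^{t/10}$. Then $Q=1_{(1-c_0,1]}(J)$ has rank at most $2e^{3t/10}$, and $Q\le\Pi$. For $f'=\Pi f$ we have
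\[
c_0\|f'-Qf\|_2^2\le\|f'\|_2^2-\|Tf'\|_2^2\le\iint\|\alpha_z\alpha_kf'-f'\|_2^2\,d\nu_r\,d\mu ,
\]
because the middle term is the variance of $\alpha_z\alpha_kf'$. Finally, $\|f-f'\|_2^2\le m(X\setminus\Omega)=O(1/t)$ by (G2), and $\|\alpha_z\alpha_kf-f\|_2\le\|\alpha_kf-f\|_2+\|\alpha_zf-f\|_2$.
\end{proof}

\begin{notation}
Let $\mathcal B_t$ be the set of elements $h=u(b')a(s)$ with $0\le b'\le1$ and $|s|\le e^{-t/4}$. Give it the probability measure $dh$ proportional to $db'\,ds$. For such $h$ and $b\in\R$ put $h\cdot b=b'+e^{-s}b$.
\end{notation}

The second lemma says that a nearly equivariant family cannot oscillate rapidly inside a subspace of small dimension.

\begin{lemma}\label{lem:fourier}
Let $(K_b)_{b\in\R}$ be a compactly supported element of $L^2(\R,L^2(\M,\tau))$, and let $Q$ be an orthogonal projection of finite rank $q$ on $L^2(\M,\tau)$. For $\beta\ge0$ and $t\ge1$, with norms taken in $L^2(db)$,
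\[
\|Q(K_{b+\beta}-K_b)\|\le C\int_{\mathcal B_t}\|\alpha_hK_b-K_{h\cdot b}\|\,dh+C\big(\beta\,q\,e^{t/4}\big)^{1/2}\|K\| ,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $\psi(b)=Q(K_{b+\beta}-K_b)$ and $\Psi(b)=\psi(b-\beta)-\psi(b)$. For every $h\in\mathcal B_t$,
\[
\|\psi\|^2=\int\langle K_b,\Psi(b)\rangle\,db=e^{-s}\int\langle K_{h\cdot b},\Psi(h\cdot b)\rangle\,db .
\]
Let $\psi_p$ and $\Psi_p$, for $1\le p\le q$, be the coordinates of $\psi$ and $\Psi$ in an orthonormal basis of the range of $Q$. Replace $K_{h\cdot b}$ by $\alpha_hK_b$ and use that $\alpha_h$ is a linear isometry. This gives
\begin{equation}\label{eq:dual}
\|\psi\|^2\le C\|\alpha_hK_b-K_{h\cdot b}\|\,\|\psi\|+C\sum_p\|I_p(s,b')\|_2,
\end{equation}
where $I_p(s,b')=\int K_b\,\overline{\Psi_p(b'+e^{-s}b)}\,db$. The Fourier transform of $I_p$ in $b'$ is
\[
\widehat K(-e^{-s}\xi)\,(e^{-i\beta\xi}-1)\,\widehat{\overline{\psi_p}}(\xi).
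\]
Now $\int_{-1}^1\|\widehat K(-e^{-s}\xi)\|_2^2\,ds\le C\|K\|^2/|\xi|$ and $|e^{-i\beta\xi}-1|^2\le2\beta|\xi|$. By Plancherel's theorem,
\[
\int_{-1}^1\int_\R\|I_p\|_2^2\,db'\,ds\le C\beta\|K\|^2\|\psi_p\|^2 .
\]
So the mean of $\|I_p\|_2$ over $\mathcal B_t$ is at most $C(\beta e^{t/4})^{1/2}\|K\|\|\psi_p\|$. Average \eqref{eq:dual} over $\mathcal B_t$ and use $\sum_p\|\psi_p\|\le q^{1/2}\|\psi\|$.
\end{proof}

\begin{notation}
For a frame $Y$ put $\rho(Y)=\int_0^1\alpha_{u(\beta)}(YY^*)\,d\beta$. For a random frame and $\theta>0$ put
\[
\Sigma_\theta(Y)=(\theta D)^{1/2}+\big(\E\,\tau((\rho(Y)-\theta)_+)\big)^{1/2}.
\]
If $\rho'\le\theta$, then $\tau((\rho-\theta)_+)\le\|\rho-\rho'\|_1$, as one sees by compressing to the support of $(\rho-\theta)_+$.
\end{notation}

The third lemma says that if $\Sigma_\theta(Y)$ is small, then every part of $Y$ oscillates along $u$.

\begin{lemma}\label{lem:mean}
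Let $Y$ be a random frame and let $P\in\M$ be a random projection, which may depend on $Y$. Then $M=\int_0^1[P\pi_{u(\beta)}Y]\,d\beta$ satisfies $\|M\|^2\le\Sigma_\theta(Y)$ for all $\theta>0$.
\end{lemma}

\begin{proof}
Put $E=P(\rho(Y)-\theta)_+P$. Operator convexity of the square gives $M^2\le P\rho(Y)P\le\theta+E$. Hence $M\le\theta^{1/2}+E^{1/2}$. Each matrix $[P\pi_{u(\beta)}Y](x)$ has rank at most $D$ and Frobenius norm at most $1$, so $\tau(M)\le D^{1/2}$ and $\|M\|_2\le1$. Therefore $\tau(M^2)\le(\theta D)^{1/2}+\tau(E)^{1/2}$. Take expectations.
\end{proof}

\begin{proposition}\label{prop:step}
There are constants $L\ge2$, $C_0$ and $t_*$ with the following property. Consider a $\delta$-flat bundle, a number $t\ge t_*$, and a random frame $Y$ such that
\[
\E(YY^*)\le\theta,\qquad\|\pi_zY-Y\|\le\eta\quad\text{for }|z|\le e^{-t/10}.
\]
Put $\ep=t^{-1/4}+\delta\theta^{1/2}t^N$ and $\theta'=te^{-t/20}$, and assume $\ep\le1$. Then there is a random frame $Y'$ such that:
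\begin{enumerate}
\item $\E(Y'Y'^*)\le\theta'$, and $\|\pi_zY'-Y'\|=O(\ep)$ for $|z|\le e^{-Lt/10}$;
\item $\Sigma_{\theta'}(Y')\le(\theta'D)^{1/2}+O(\ep^{1/2})$;
\item $\En(Y')\le\En(Y)+O(\eta+\ep)$;
\item $\|Y\|^2-\|Y'\|^2\le C_0\big(\En(Y)-\En(Y')\big)+O\big(\eta+\ep+\Sigma_\theta(Y)\big)$;
\item $\|\alpha_{u(1)}[Y]-[Y]\|^2=O\big(\En(Y)+\|Y'\|^2+\eta+\ep\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\eta\le2$. The symbol $\approx$ means that the difference has norm $O(\ep)$.

\emph{Smoothing.} Let $r=e^{-t/10}$ and $\tilde Y=\int\pi_zY\,d\nu_r(z)$. This is a random frame with $\|\tilde Y-Y\|\le\eta$. Since $\tilde Y\tilde Y^*\le\int\alpha_z(YY^*)\,d\nu_r$, we have $\E(\tilde Y\tilde Y^*)\le\theta$. By Lemma~\ref{lem:curv},
\begin{equation}\label{eq:mult}
\pi_g\pi_hY\approx\pi_{gh}Y,\qquad\pi_g\pi_h\tilde Y\approx\pi_{gh}\tilde Y\qquad\text{if }|g|,|h|=O(t).
\end{equation}
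Left translation by $z$ with $|z|\le r$ changes $\nu_r$ by $O(|z|/r)$ in total variation. Hence
\begin{equation}\label{eq:smooth}
\pi_z\tilde Y\approx\tilde Y\qquad\text{if }|z|\le e^{-t/5}.
\end{equation}

\emph{Transport.} Let $g_b=u(b)a(t)$. Put $F_b=\pi_{g_b}\tilde Y$ for $b\in[0,t]$ and $F_b=0$ otherwise. For families indexed by $b\in\R$ we use the norm
\[
\|F\|^2=\frac1t\int_\R\E\|F_b\|_2^2\,db .
\]
A family of frames supported in $[0,t]$ is regarded as a random frame by choosing $b$ uniformly in $[0,t]$, independently of $Y$. We claim that, for $L$ large,
\begin{align}
\pi_hF_b&\approx F_{h\cdot b}&&\text{for }h\in\mathcal B_t,\label{eq:a}\\
\pi_zF_b&\approx F_b&&\text{for }|z|\le e^{-Lt/10},\label{eq:b}\\
F_{b+e^{-t}\beta}&\approx1_{[0,t]}(b)\,\pi_{g_b}\pi_{u(\beta)}\tilde Y&&\text{for }0\le\beta\le1,\label{eq:c}\\
\En(F)&=\En(Y)+O(\eta+\ep).\label{eq:d}
\end{align}
These follow from \eqref{eq:mult}, \eqref{eq:smooth} and the four identities
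\[
hg_b=g_{h\cdot b}\,a(s),\qquad zg_b=g_b(g_b^{-1}zg_b),\qquad g_{b+e^{-t}\beta}=g_bu(\beta),\qquad kg_b=g_bk\quad(k\in H_j).
\]
For \eqref{eq:b} we use $|g_b^{-1}zg_b|\le\|\Ad g_b^{-1}\|\,|z|\le e^{O(t)}|z|$; this determines $L$. In \eqref{eq:a} and \eqref{eq:c}, the values of $b$ for which exactly one of the two indices lies in $[0,t]$ form a set of measure $O(1)$. They contribute $O(t^{-1/2})$.

\emph{Cutting.} For each value of $Y$ put $\rho=t^{-1}\int F_bF_b^*\,db$, so that $\Tr\rho(x)\le1$. Consider the numbers $\kappa=e^{-t/20}t^{-p}$ for integers $0\le p\le t/(20\log t)$. The intervals $(\kappa/t,\kappa]$ are disjoint, so we can take the first $\kappa$ with
\[
\tau\big(\rho\,1_{(\kappa/t,\kappa]}(\rho)\big)\le\frac{20\log t}{t}.
\]
Define
\[
P=1_{(\kappa,\infty)}(\rho),\qquad A_b=PF_b,\qquad B_b=(1-P)F_b,\qquad Y'=B .
\]
Then $\rank P(x)\le1/\kappa\le e^{t/10}$, and
\begin{equation}\label{eq:low}
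\int B_bB_b^*\,db=t\rho(1-P)\le\theta' .
\end{equation}

Let $P'\ge P$ be any projection with $\tau(P')\le2/\kappa$ that does not depend on $b$. Then $P'F_b-A_b=P'B_b$, and
\[
\frac1t\int\|P'B_b\|_2^2\,db=\tau\big(P'\rho(1-P)\big)\le\frac{20\log t}t+\frac\kappa t\cdot\frac2\kappa=O(\ep^2).
\]
Given $g\in H$, put $P_g=P\vee\alpha_g(P)$. Applying this estimate to $P_g$ and to $\alpha_g^{-1}(P_g)$ gives
\begin{equation}\label{eq:cut}
P_gF\approx A,\qquad P_g\pi_gF\approx\pi_gA,\qquad(1-P_g)F\approx B,\qquad(1-P_g)\pi_gF\approx\pi_gB .
\end{equation}
It follows that \eqref{eq:a} and \eqref{eq:b} also hold with $A$ or $B$ in place of $F$. Together with \eqref{eq:low}, this proves (1). It also shows that the mean $\|\cdot\|_1$-distance between $\rho(B_b)$ and $\int_0^1B_{b+\beta}B_{b+\beta}^*\,d\beta$ is $O(\ep)$. The latter is at most $\theta'$ by \eqref{eq:low}, which proves (2).

For $k$ in the support of $\mu$, apply the pinching inequality
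\[
\|P_kfP_k\|_1+\|(1-P_k)f(1-P_k)\|_1\le\|f\|_1
\]
to $f=\alpha_k(F_bF_b^*)-F_bF_b^*$. With \eqref{eq:ineq}, \eqref{eq:d} and \eqref{eq:cut} we obtain
\begin{equation}\label{eq:add}
\En(A)+\En(Y')\le\En(Y)+O(\eta+\ep).
\end{equation}
In particular (3) holds.

\emph{The discarded part.} Let $K_b=[A_b]\in P\M P$. By \eqref{eq:ineq} we have $\alpha_hK_b\approx K_{h\cdot b}$ for $h\in\mathcal B_t$, and $\alpha_zK\approx K$ for $|z|\le e^{-Lt/10}$. Also $\int\|\alpha_kK-K\|^2\,d\mu\le\En(A)$.

For each value of $Y$, take $Q$ from Lemma~\ref{lem:rank}, and apply Lemma~\ref{lem:fourier} with the shift $e^{-t}\beta$. Since $e^{-t}\cdot2e^{3t/10}\cdot e^{t/4}=O(\ep^2)$, the two lemmas give
\begin{equation}\label{eq:slow}
\|K_{b+e^{-t}\beta}-K_b\|^2\le C\En(A)+O(\ep)\qquad(0\le\beta\le1).
\end{equation}
By \eqref{eq:c}, on $[0,t]$ the family $K_{b+e^{-t}\beta}$ is within $O(\eta+\ep)$ of
\[
[P\pi_{g_b}\pi_{u(\beta)}Y]=\alpha_{g_b}\big[\alpha_{g_b}^{-1}(P)\,\pi_{u(\beta)}Y\big].
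\]
By Lemma~\ref{lem:mean}, the mean of this expression over $\beta$ has squared norm at most $\Sigma_\theta(Y)$. Averaging \eqref{eq:slow} over $\beta$ therefore gives, for some constant $C_0$,
\[
\|A\|^2=\|K\|^2\le C_0\En(A)+O\big(\eta+\ep+\Sigma_\theta(Y)\big).
\]
Now $\|A\|^2+\|Y'\|^2=\|\tilde Y\|^2\ge\|Y\|^2-2\eta$, so (4) follows from \eqref{eq:add}.

Finally, $\|K-[F]\|\le\sqrt2\|Y'\|$. On $[0,t]$ we have $[F_b]=\alpha_{g_b}[\tilde Y]$ and $[F_{b+e^{-t}}]\approx\alpha_{g_b}\alpha_{u(1)}[\tilde Y]$. So (5) follows from \eqref{eq:add} and the case $\beta=1$ of \eqref{eq:slow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Let $T\ge t_*$ satisfy $e^{-T/10}\le r$, and let $\delta\le1$. Put
\[
t_p=L^p(T+100\log D),\qquad\theta_0=1/D,\qquad\theta_{p+1}=t_pe^{-t_p/20},\qquad\ep_p=t_p^{-1/4}+\delta\theta_p^{1/2}t_p^N .
\]
We have $\ep_0\le T^{-1/4}+\delta\sup_{D\ge1}D^{-1/2}(T+100\log D)^N$, and the supremum is finite. If $T$ is large, then $\ep_p\le2t_p^{-1/4}$ for $p\ge1$. Moreover $\theta_{p+1}D\le t_pe^{-t_p/25}$. Hence
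\[
\Delta=\sum_{p\ge0}\big(\ep_p^{1/2}+(\theta_{p+1}D)^{1/2}\big)
\]
can be made arbitrarily small, uniformly in $d$ and $D$, by choosing first $T$ and then $\delta$.

Let $Y_0=Y$ and $\eta_0=\sup_{|z|\le r}\|\pi_zY-Y\|_2$. By part (1) of Proposition~\ref{prop:step}, we can apply the proposition repeatedly with the parameters $t_p$, $\theta_p$ and $\eta_p$, where $\eta_{p+1}=O(\ep_p)$. This gives random frames $Y_1,Y_2,\dots$. The bundle has finite rank, so $\|Y_p\|^2\le d\,\theta_p\to0$. Sum (4) over $p\ge1$, and use (2) and then (3). We get
\[
\|Y_1\|^2\le C_0\En(Y_1)+O(\Delta)\le C_0\En(Y)+O(\eta_0+\Delta).
\]
The theorem follows by inserting this in (5) for $p=0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:cover} and~\ref{thm:fixed}}\label{sec:proofs}

We pass from projections to positive operators by a device of Connes \cite{Co}. For positive $f,f'\in\M$,
\begin{equation}\label{eq:connes}
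\|f-f'\|_2^2\le\int_0^\infty\|1_{(y,\infty)}(f^2)-1_{(y,\infty)}(f'^2)\|_2^2\,dy\le\|f-f'\|_2\|f+f'\|_2 .
\end{equation}
Indeed, the middle term is the integral of $|s^2-s'^2|$ against the joint spectral measure $E\times E'\mapsto\tau(1_E(f)1_{E'}(f'))$.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\xi\in\Ind V$ be fixed by $H_j$. Let $i\ne j$, and take $a$ and $u$ as in Section~\ref{sec:poincare}. It suffices to prove that $u(1)\xi=\xi$. Indeed, the pair $(a,u)$ can be replaced by any conjugate, and the conjugates of $u(1)$ generate a dense subgroup of $H_i$.

The maps that take a matrix to the positive and negative parts of its real and imaginary parts are Lipschitz for $\|\cdot\|_2$, uniformly in the dimension. They commute with unitary conjugation. So we may assume that the values of $\xi$ are represented by positive matrices.

Let $v$ be in the essential range of $\xi$. The function $x\mapsto\dist(\xi(x),\Lambda v)$ is $H_j$-invariant. By (G1) it is constant almost everywhere, hence zero. If $v=0$ we are done. Otherwise we rescale so that $v=(v_n)$ with $v_n\ge0$ and $\|v_n\|_2=1$.

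Fix $\zeta>0$. Choose a Borel map $\ell\colon X\to\Lambda$ such that $\xi'(x)=\ell(x)v$ satisfies $\|\xi-\xi'\|\le\zeta$. Translation is continuous in $L^1(H)$. So there is $r>0$ such that, for $|z|\le r$, we have $c(z,x)=e$ and $\ell(zx)=\ell(x)$ outside a set of measure at most $\zeta^2/4$.

Consider the bundle attached to $\varphi_n$ by Proposition~\ref{prop:bundle}, and put
\[
f_n(x)=\varphi_n(\ell(x))\,v_n\,\varphi_n(\ell(x))^* .
\]
The projection $p_y=1_{(y,\infty)}(f_n^2)$ has constant rank $D(y)$, and $\int_0^\infty D(y)\,dy=1$. If $D=D(y)\ge1$, let $\iota$ be an isometry from $\C^D$ onto the range of $1_{(y,\infty)}(v_n^2)$. The frame $Y(x)=D^{-1/2}\varphi_n(\ell(x))\iota$ satisfies $YY^*=p_y/D$, and $\|\pi_zY-Y\|_2\le\zeta$ for $|z|\le r$. For all large $n$ and all $y$, Theorem~\ref{thm:poincare} gives
\[
\|\alpha_{u(1)}p_y-p_y\|_2^2\le C_1\int\|\alpha_kp_y-p_y\|_1\,d\mu(k)+(C_1+1)\zeta D(y).
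\]
We have $\|\alpha_kp_y-p_y\|_1\le(2D(y))^{1/2}\|\alpha_kp_y-p_y\|_2$. Integrate over $y$, and use \eqref{eq:connes} together with the inequalities of Cauchy--Schwarz and Jensen. This gives
\[
\|\alpha_{u(1)}f_n-f_n\|_2^2\le2C_1\Big(\int\|\alpha_kf_n-f_n\|_2^2\,d\mu(k)\Big)^{1/4}+(C_1+1)\zeta .
\]
Split the left side and the integral according to the values of $c(g,x)$, $\ell(x)$ and $\ell(gx)$, where $g$ is $u(1)$ or $k$. Each becomes a countable convex combination of terms bounded by $4$, with weights that do not depend on $n$. We may therefore pass to the limit along $\omega$, and we obtain
\[
\|u(1)\xi'-\xi'\|^2\le2C_1(2\zeta)^{1/2}+(C_1+1)\zeta .
\]
Letting $\zeta\to0$ gives $u(1)\xi=\xi$.
\end{proof}

\begin{proposition}\label{prop:cohom}
Let $V$ be a conjugation representation. Every $2$-cocycle $\Phi$ of $\Lambda$ with values in $V$ and of polynomial growth is a pointwise limit of coboundaries.
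\end{proposition}

\begin{proof}
Replace $V$ by a separable invariant subspace that contains the values of $\Phi$. Decompose $\Ind V$ as a direct integral of irreducible representations $\varrho$. By Theorem~\ref{thm:fixed}, almost every $\varrho$ is either trivial or nontrivial on every $H_j$. We claim that the continuous cohomology $H^2_c(H,\varrho)$ vanishes in both cases.

For trivial $\varrho$ this holds because $H$ is simply connected and semisimple. If the center $Z(H)$ acts by a nontrivial character, then all cohomology vanishes. Otherwise $\varrho$ is a faithful irreducible unitary representation of $H/Z(H)$. By the vanishing theorem of Borel--Wallach and Zuckerman \cite[V.3.4]{BW}, $H^p_c(H/Z(H),\varrho)=0$ for $p<\rank G$, and so for $p\le2$. The Hochschild--Serre spectral sequence for $Z(H)$ then proves the claim.

Reduced cohomology vanishes for a direct integral if it vanishes for almost every component \cite[Theorem 7.2]{Bl}. Hence $\overline H{}^2_c(H,\Ind V)=0$.

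View $\Ind V$ as a space of functions $\xi\colon H\to V$ with $\xi(h\lambda)=\lambda^{-1}\xi(h)$. The map $\varpi(h)=h\,\sigma(h^{-1}\Lambda)$ from $H$ to $\Lambda$ satisfies $\varpi(\lambda h)=\lambda\varpi(h)$ and $|\varpi(h)|\le2|h|$. It equals $e$ on some ball $\{|h|\le r\}$. Write $\Phi$ in homogeneous form and put
\[
\tilde\Phi(g_0,g_1,g_2)(h)=\Phi\big(\varpi(h^{-1}g_0),\varpi(h^{-1}g_1),\varpi(h^{-1}g_2)\big).
\]
By (G2) and polynomial growth, $\tilde\Phi$ is a locally bounded measurable cocycle with values in $\Ind V$. Continuous cohomology, with its topology, can be computed with $L^2_{\rm loc}$ cochains \cite[\S3]{Bl}. So $\tilde\Phi$ is a limit in $L^2_{\rm loc}$ of coboundaries of $H$-equivariant cochains.

By Fubini's theorem these cochains have the form $(g_0,g_1)\mapsto\big(h\mapsto b_p(h^{-1}g_0,h^{-1}g_1)\big)$, where $b_p\in L^2_{\rm loc}(H\times H,V)$ is $\Lambda$-equivariant. Restricting $h$ to a neighborhood of $e$ shows that $db_p\to\Phi\circ(\varpi\times\varpi\times\varpi)$ in $L^2_{\rm loc}$. Thus the cochains
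\[
\beta_p(\lambda_0,\lambda_1)=\iint b_p(\lambda_0z_0,\lambda_1z_1)\,d\nu_r(z_0)\,d\nu_r(z_1)
\]
satisfy $d\beta_p\to\Phi$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
This is the argument of \cite[\S3]{DGLT}, for which approximation by coboundaries is enough. It suffices to find $C$ such that every $\varphi$ with $\df(\varphi)\le1/C$ is within $C\df(\varphi)$ of some $\psi$ with $\df(\psi)\le\df(\varphi)/2$. Iteration then gives a representation within $2C\df(\varphi)$ of $\varphi$.

Suppose that $\varphi_n$ is a counterexample for $C=n$, and let $\delta_n=\df(\varphi_n)\in(0,1/n]$. Let $V$ be the conjugation representation. The unitaries $w_n(\lambda,\lambda')=\varphi_n(\lambda)\varphi_n(\lambda')\varphi_n(\lambda\lambda')^*$ satisfy
\[
w_n(\lambda,\lambda')\,w_n(\lambda\lambda',\lambda'')=\varphi_n(\lambda)w_n(\lambda',\lambda'')\varphi_n(\lambda)^*\,w_n(\lambda,\lambda'\lambda'').
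\]
By Lemma~\ref{lem:poly} and the submultiplicativity of $\|\cdot\|_2$, the sequence $\Phi=((w_n-1)/\delta_n)_n$ defines a skew-adjoint $2$-cocycle of polynomial growth with values in $V$.

Let $\beta=(\beta_n)\colon\Lambda\to V$ be a skew-adjoint cochain, and put $\psi_n(\lambda)=\exp(-\delta_n\beta_n(\lambda))\varphi_n(\lambda)$. Expanding to first order gives
\[
\lim_\omega\delta_n^{-1}\|\psi_n(\lambda)\psi_n(\lambda')-\psi_n(\lambda\lambda')\|_2=\|(\Phi-d\beta)(\lambda,\lambda')\| .
\]
The defect of $\psi_n|_S$ is at most a constant times the maximum of finitely many of the norms on the left. By Proposition~\ref{prop:cohom}, after taking skew-adjoint parts, we can choose $\beta$ so that $\lim_\omega\df(\psi_n|_S)/\delta_n<1/2$. Since $\dist(\psi_n,\varphi_n)=O(\delta_n)$, this contradicts the choice of $\varphi_n$.
\end{proof}

\section{From the universal cover to the lattice}\label{sec:descent}

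It remains to see that the representations given by Theorem~\ref{thm:cover} are trivial on $Z$. Fix generators $z_1,\dots,z_k$ of $Z$.

\begin{lemma}\label{lem:center}
In each case of Theorem~\ref{thm:lattice} there is $\ep_0>0$ such that every finite-dimensional unitary representation $\psi$ of $\Lambda$ with $\max_p\|\psi(z_p)-1\|_2<\ep_0$ is trivial on $Z$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is irreducible, of dimension $d$. Then $Z$ acts by a character $\chi$, and
\begin{equation}\label{eq:chi}
d\max_p|\chi(z_p)-1|^2<\ep_0^2 .
\end{equation}

Suppose first that $\Gamma$ has the congruence subgroup property. This includes case (1), because the congruence kernel of an isotropic group of higher rank is finite; see \cite{Ra} and the survey \cite{PR}. By Deligne's theorem \cite{De}, in the form of \cite[Theorem 2.11]{BLSW}, the intersection of the finite index subgroups of $\Lambda$ has finite index in $Z$. The group $\psi(\Lambda)$ is residually finite by Malcev's theorem, so $\chi$ is trivial on this intersection. Thus $\chi$ belongs to a fixed finite set, and it is trivial if $\ep_0$ is small.

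Now suppose that $\Gamma$ is cocompact and that $G$ has no factor locally isomorphic to $\SL_2(\R)$. Let $\tilde K\subset H$ be the preimage of a maximal compact subgroup of $G$. It is the product of a compact group and $\R^q$, with one coordinate for each Hermitian factor. The group $Z$ projects with finite kernel onto a lattice in $\R^q$. If $\ep_0$ is small, then $\chi$ is the restriction of a character $e^{i\vartheta}$ of $\tilde K$, where $\vartheta\in(\R^q)^*$ and $|\vartheta|=O(\max_p|\chi(z_p)-1|)$.

Let $\Lambda_0$ be the preimage of a torsion-free subgroup of finite index in $\Gamma$, and let $M$ be the closed manifold $\Lambda_0\backslash H/\tilde K$. The identifications
\[
(h,v)\sim\big(\lambda hg,\ e^{i\vartheta(g)}\psi(\lambda)v\big)\qquad(\lambda\in\Lambda_0,\ g\in\tilde K)
\]
on $H\times\C^d$ define a vector bundle $E$ of rank $d$ over $M$. The canonical connection on $H\to H/\tilde K$ induces a connection on $E$ whose curvature is scalar. Its Chern--Weil form is $\Omega_\vartheta\cdot1$, where $\Omega_\vartheta=\sum_p\vartheta_p\Omega_p$ and the $\Omega_p$ are fixed nonzero multiples of the K\"ahler forms of the Hermitian factors.

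So the integral class $c_1(E)^2-2c_2(E)$ is represented by $d\cdot\Omega_\vartheta^2$. This form is parallel, hence harmonic. Each Hermitian factor has complex dimension at least two, so $\Omega_p^2\ne0$. Hence the $L^2$ norm of $\Omega_\vartheta^2$ is comparable to $|\vartheta|^2$. The integral classes are discrete in $H^4(M,\R)$. Therefore either $\vartheta=0$ or $d|\vartheta|^2$ is bounded below by a positive constant that depends only on $M$. By \eqref{eq:chi}, $\vartheta=0$ if $\ep_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\varphi$ be a quasi-representation of $\Gamma$ with small defect $\delta$. Composing with $\Lambda\to\Gamma$ on the generators of $\Lambda$ gives a quasi-representation of $\Lambda$. Its defect is $O(\delta)$, and its values at the $z_p$ are within $O(\delta)$ of $1$. By Theorem~\ref{thm:cover} it is within $O(\delta)$ of a representation $\psi$. By Lemma~\ref{lem:center}, $\psi$ factors through $\Gamma$. The resulting representation of $\Gamma$ is within $O(\delta)$ of $\varphi$.
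\end{proof}

A finitely presented group is \emph{Frobenius approximable} if it has quasi-representations $\varphi_n$ with $\df(\varphi_n)\to0$ and $\limsup_n\|\varphi_n(\lambda)-1\|_2>0$ for all $\lambda\ne e$.

\begin{corollary}
If $\Gamma$ is not cocompact and $G$ has a Hermitian factor, then $\Lambda$ is not Frobenius approximable. This applies to the preimage of the Hilbert modular group $\SL_2(\mathcal O_K)$ in $\widetilde{\SL_2(\R)}{}^{\,n}$, for every totally real field $K$ of degree $n\ge3$.
\end{corollary}

\begin{proof}
Here $Z$ is infinite. As in the proof of Lemma~\ref{lem:center}, some $z\ne e$ in $Z$ is killed by every finite-dimensional representation of $\Lambda$. By Theorem~\ref{thm:cover}, $\|\varphi_n(z)-1\|_2\to0$ whenever $\df(\varphi_n)\to0$.
\end{proof}

\begin{remark}
We used that the rank is at least three in two places: for the Dehn function in (G3), and for the vanishing theorem in Proposition~\ref{prop:cohom}. Theorem~\ref{thm:fixed} therefore also holds for cocompact irreducible lattices in $\SL_2(\R)\times\SL_2(\R)$. For these lattices, products of discrete series representations have cohomology in degree two, and our argument does not show that the obstruction vanishes.
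\end{remark}

\end{document}
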